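\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Otwo}{\mathcal{O}_2}
\DeclareMathOperator{\Germ}{Germ}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[An $\mathcal O_2$-embedding theorem for Cartan pairs]{Reverse orbit-breaking and an $\mathcal O_2$-embedding theorem for Cartan pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

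\begin{document}

\begin{abstract}
We prove a version of Kirchberg's $\Otwo$-embedding theorem for groupoids. A twisted \'etale groupoid whose unit space is the Cantor set is an open subgroupoid of a model for $\Otwo$, with the same unit space, if and only if it is amenable and effective. Equivalently, a separable unital $\mathrm C^*$-algebra with a Cartan subalgebra $D$ of Cantor spectrum is nuclear if and only if it embeds into $\Otwo$ in such a way that $D$ is still Cartan. The model can be chosen principal, or untwisted, whenever the given groupoid is. For arbitrary compact unit spaces and arbitrary isotropy, we show that the $\mathrm C^*$-algebra of every amenable twisted \'etale groupoid embeds into $\Otwo$ compatibly with a $\mathrm C^*$-diagonal. Any countable family of groupoids can be accommodated in one model, but no model accommodates all of them. The method is to break orbits until the groupoid is AF, and then to restore them in general position inside a larger groupoid.
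\end{abstract}

\maketitle

\section*{Introduction}

Kirchberg's embedding theorem states that every separable exact $\mathrm C^*$-algebra is a subalgebra of the Cuntz algebra $\Otwo$ \cite{KP}. It is one of the foundations of the classification of Kirchberg algebras by $K$-theory \cite{Phillips}. The embeddings it provides come from an approximation argument, and they take no account of any further structure that the algebra may have.

Many nuclear $\mathrm C^*$-algebras do have further structure, because they are built from dynamical systems. By the work of Kumjian and Renault \cite{Kumjian, RenaultCartan}, the dynamics is recorded by a Cartan subalgebra, or equivalently by a twisted \'etale groupoid. Every classifiable $\mathrm C^*$-algebra arises in this way \cite{LiCartan}, and even has a $\mathrm C^*$-diagonal \cite{ES2}. With the objects modelled, one would like to know whether the basic theorems about maps between them hold at the level of groupoids.

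Deeley, Putnam and Strung \cite{DPS} took a step in this direction. They build Deaconu--Renault groupoids modelling $\Otwo$ and break orbits along suitable closed sets. This yields open subgroupoids that model all stable UCT Kirchberg algebras, and many unital ones, together with explicit embeddings into $\Otwo\otimes\mathcal K$ or $\Otwo$. In their construction one prescribes the $K$-theory, and the groupoid is an output. Kirchberg's theorem suggests asking for much more. If the \emph{groupoid} is prescribed, can it be obtained by breaking orbits in a model for $\Otwo$? In other words, is it an open subgroupoid of such a model, with the same unit space?

We answer this question completely for groupoids over the Cantor set. There are two evident necessary conditions: the groupoid must be amenable and effective. Theorem~\ref{thm:main} says that they are sufficient. The groupoid may be twisted, it need not be minimal, and there is no restriction on its homology, its isotropy groups or its dynamic asymptotic dimension. Thus, if $A$ is any separable unital nuclear $\mathrm C^*$-algebra and $D\subset A$ is any Cartan subalgebra with Cantor spectrum, then there are unital inclusions
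\[ D\subset A\subset \Otwo \]
in which the same algebra $D$ is Cartan in $\Otwo$. If $D$ is a $\mathrm C^*$-diagonal in $A$, then it can be made a $\mathrm C^*$-diagonal in $\Otwo$. This applies, for instance, to the crossed product of every free action of a countable amenable group on the Cantor set. If the Cartan subalgebra is allowed to grow, then the assumptions on the unit space and the isotropy can be dropped. Theorem~\ref{thm:general} embeds the $\mathrm C^*$-algebra of every amenable twisted \'etale groupoid with compact unit space into $\Otwo$, compatibly with a $\mathrm C^*$-diagonal.

The main difficulty is to enlarge a groupoid without losing amenability. To make it minimal and purely infinite one must add new partial homeomorphisms of the same space. If they satisfy no relations with the old ones, then the result is a free product, which is usually not amenable. Since the given groupoid is arbitrary, it has no symmetries from which relations could be drawn. We get around this by running orbit-breaking backwards. First we break a meagre set of orbits, so that what remains is an AF groupoid. This is flexible enough to be placed inside a fixed purely infinite groupoid $\J$, and we can place it so that no two broken orbits are joined by $\J$. Then we restore the broken orbits. Each orbit of the resulting groupoid is either an orbit of $\J$ or contains exactly one restored orbit, and amenability can be checked separately in the two cases. Alternating this construction with a Toeplitz extension removes the $K$-theory.

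Apart from \cite{DPS}, the closest earlier results concern the standard Cuntz groupoid. Brownlowe and S{\o}rensen embed Leavitt path algebras of countable graphs into the Leavitt algebra $L_2$ \cite{BS1}, and Nyland and Ortega obtain corresponding embeddings for graph groupoids and AF groupoids \cite{NO}. On the other hand, the rigidity theorems in \cite{BS2, GG} show that this target is too small for a general theorem. We will see that every fixed target is too small (Proposition~\ref{prop:nouniversal}), although one model suffices for any countable family. Principal models for $\Otwo$ and other Kirchberg algebras were constructed in \cite{SW, ES1}. Two of our ingredients adapt familiar ideas. The dense AF subgroupoid is a form of the generic hyperfiniteness theorem of Sullivan, Weiss and Wright \cite{SWW}. The placement argument is a back-and-forth construction in the tradition of Krieger \cite{Krieger}. Gluing orbits along thin closed sets also underlies the absorption theorems for AF relations \cite{GPS, MR}.

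The paper is organized as follows. Section~\ref{sec:prelim} collects background and introduces two auxiliary groupoids. In Section~\ref{sec:break} we break orbits down to an AF subgroupoid, and in Section~\ref{sec:position} we put that subgroupoid in general position. The orbits are restored in Section~\ref{sec:restore}. The embedding theorem is proved in Section~\ref{sec:O2} and extended to arbitrary unit spaces in Section~\ref{sec:general}. Section~\ref{sec:examples} contains consequences and examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groupoids}
Unless we say otherwise, groupoids are second countable, locally compact, Hausdorff and \'etale; see \cite{Sims} for background. The product $gh$ is defined when $s(g)=r(h)$. For a set $E$ of units, $\G|_E$ consists of the arrows with source and range in $E$. A subgroupoid is \emph{wide} if it contains every unit. A \emph{Cantor groupoid} is one whose unit space is a Cantor set.

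A groupoid is \emph{principal} if all isotropy groups are trivial, and \emph{effective} if the interior of the isotropy is the unit space. In an effective groupoid, the units with trivial isotropy are dense. Moreover, an arrow is determined by the germ of the partial homeomorphism given by any open bisection through it \cite[Section 3]{RenaultCartan}. We therefore regard effective groupoids with unit space $X$ as open subgroupoids of $\Germ(X)$, the groupoid of all germs of partial homeomorphisms of $X$. The groupoid $\Germ(X)$ is \'etale and effective, but in general neither Hausdorff nor second countable.

\begin{definition}
Clopen sets $U,V$ of units are \emph{equivalent} if some compact open bisection has source $U$ and range $V$. A Cantor groupoid is \emph{clopen-transitive} if any two non-empty clopen sets of units are equivalent.
\end{definition}

Amenability passes to open subgroupoids, products, transformation groupoids and increasing unions of open subgroupoids. AF groupoids and Deaconu--Renault groupoids are amenable \cite{ADR, Sims}. We also use the following result.

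\begin{theorem}[Renault \cite{RenaultBorel}]\label{thm:borel}
A groupoid $\G$ is amenable if and only if there are probability measures $m_n^x$ on $r^{-1}(x)$, for $n\in\N$ and $x\in\G^{(0)}$, depending in a Borel way on $x$, such that
\[ \lim_{n\to\infty}\|g\,m_n^{s(g)}-m_n^{r(g)}\|_1=0\quad\text{for every } g\in\G. \]
\end{theorem}

\subsection{Twists and Cartan subalgebras}
A \emph{twist} over $\G$ is a locally trivial central extension $\G^{(0)}\times\T\to\Sigma\to\G$. If $\G$ is effective, then $C_0(\G^{(0)})$ is a Cartan subalgebra of $C^*_r(\G,\Sigma)$, and it is a $\mathrm C^*$-diagonal exactly when $\G$ is principal. Every Cartan subalgebra $D$ of a separable $\mathrm C^*$-algebra arises in this way, with $\G$ the groupoid of germs of the partial homeomorphisms induced by the normalizers of $D$ \cite{Kumjian, RenaultCartan}. The algebra $C^*_r(\G,\Sigma)$ is nuclear if and only if $\G$ is amenable \cite{Takeishi}, and in that case it satisfies the UCT \cite{BarlakLi}.

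\begin{definition}
We say that $(\HH,\Omega)$ \emph{extends} $(\G,\Sigma)$ if $\G$ is a wide open subgroupoid of $\HH$ and $\Omega|_\G=\Sigma$. We say that $(\HH,\Omega)$ is a \emph{model} for a $\mathrm C^*$-algebra $B$ if $\HH$ is effective and $C^*_r(\HH,\Omega)\cong B$.
\end{definition}

An extension gives an inclusion $C^*_r(\G,\Sigma)\subset C^*_r(\HH,\Omega)$ which is the identity on $C_0(\G^{(0)})$. The next lemma is standard.

\begin{lemma}\label{lem:pi}
Let $\HH$ be an effective, clopen-transitive Cantor groupoid with a twist $\Omega$. Then $C^*_r(\HH,\Omega)$ is simple and purely infinite.
\end{lemma}

\begin{proof}
Let $X=\HH^{(0)}$ and let $P$ be the faithful conditional expectation onto $C(X)$. Let $a\geq0$ with $\|P(a)\|=1$. Choose a unit $x$ with trivial isotropy and $P(a)(x)>3/4$, and a compactly supported $b$ with $\|a-b\|<1/8$. The support of $b-P(b)$ is a compact subset of $\HH\setminus X$, so it contains no arrow from $x$ to $x$. Hence there is a clopen set $U\ni x$ such that it contains no arrow from $U$ to $U$, and such that $P(a)>3/4$ on $U$. Then $1_Ub1_U=P(b)1_U$, and so $1_Ua1_U\geq\frac12 1_U$. Circle bundles over the Cantor set are trivial, so a bisection from $X$ onto $U$ gives an isometry $v$ with $vv^*=1_U$. Thus $v^*av$ is invertible, and $c^*ac=1$ for some $c$. As the algebra is not $\mathbb C$, it is simple and purely infinite.
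\end{proof}

\subsection{Towers}
Let $\G$ be a Cantor groupoid with unit space $X$. A \emph{tower system} in $\G$ is a finite family of non-empty compact open bisections $e^t_{ij}$, where $t\in T$ and $1\leq i,j\leq n_t$, such that
\[ e^t_{ij}e^t_{jk}=e^t_{ik},\qquad (e^t_{ij})^{-1}=e^t_{ji}, \]
and the sets $e^t_{ii}$ form a partition of $X$. These sets are the \emph{levels}, and $e^t_{11}$ is the \emph{base} of the tower $t$. The unions of tower systems are exactly the wide, compact, open, principal subgroupoids, which we call \emph{elementary}. A groupoid is \emph{AF} if it is the union of an increasing sequence of elementary subgroupoids; see \cite[Section 3]{GPS}.

There are two operations on tower systems. A partition of a base into non-empty clopen sets \emph{cuts} that tower into several towers of the same height. Given several towers, and compact open bisections from the base of the first onto the bases of the others, we can \emph{stack} them to form one tower. After either operation, each old bisection is a disjoint union of new ones.

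Cutting can make all levels as small as we like. If $\A\subset\A'$ are elementary, then any tower system for $\A$ can be turned into one for $\A'$ by cutting and then stacking. To see this, take a tower system for the reduction of $\A'$ to the union of the bases, with each level contained in one base.

\subsection{Two auxiliary groupoids}
For a local homeomorphism $\varphi$ of a compact metric space, the Deaconu--Renault groupoid consists of the triples $(x,m-n,y)$ with $\varphi^m(x)=\varphi^n(y)$. It is principal if $\varphi$ has no periodic points. We write $\Z_2$ for the $2$-adic integers.

\begin{lemma}\label{lem:J}
There is an amenable, principal, clopen-transitive Cantor groupoid $\J$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the shift on $\{0,1\}^\N$, and let $\mathcal D$ be the Deaconu--Renault groupoid of the map $\varphi(x,z)=(\sigma(x),z+1)$ on $\{0,1\}^\N\times\Z_2$. Let $\mathcal R$ be the AF groupoid of tail equivalence on $\prod_{n\geq2}\{1,\dots,n\}$. Both are amenable, principal and minimal, and hence so is $\J=\mathcal D\times\mathcal R$.

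Write $\langle U\rangle$ for the class of a clopen set $U$ in the type semigroup of $\J$. Two clopen sets have the same class exactly when they are equivalent. Call a set \emph{basic} if it has the form $V\times C$, where $V=[w]\times(a+2^k\Z_2)$ for a word $w$ and some $k\geq1$, and $C$ is a cylinder set.

Fix a basic set and put $m=2^{2^k}-1$. The map $\varphi^{|w|}$ carries $V$ homeomorphically onto a set $V'=\{0,1\}^\N\times(a'+2^k\Z_2)$. The set $V'$ splits into $m+1$ clopen pieces, each of which $\varphi^{2^k}$ carries homeomorphically onto $V'$. The cylinder $C$ splits into $m$ clopen sets $C_1,\dots,C_m$ which are equivalent in $\mathcal R$. So $u=\langle V\times C_1\rangle$ satisfies $(m+1)u=u$, and $\langle V\times C\rangle=mu$. It follows that the class $e$ of any basic set satisfies $e+e=e$.

Let $e,f$ be the classes of two basic sets. By minimality, $e\leq nf=f$ for some $n$. Writing $f=e+v$ gives $e+f=f$, and by symmetry $e+f=e$. So $e=f$. Every non-empty clopen set is a finite disjoint union of basic sets, and therefore has class $e$.
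\end{proof}

\begin{example}\label{ex:S}
Consider the compact, totally disconnected space
\[ W=\{(1/n,n)\mid n\geq1\}\cup(\{0\}\times\Z_2)\subset[0,1]\times\Z_2 . \]
Define $\psi(1/n,n)=(1/(n+1),n+1)$ and $\psi(0,z)=(0,z+1)$. The point $p=(1,1)$ is isolated, and $\psi$ is a homeomorphism from $W$ onto $W\setminus\{p\}$ with no periodic points. Its Deaconu--Renault groupoid $\Sh$ is amenable and principal. The map $\psi$ gives an isometry $v\in C^*(\Sh)$ with $1-vv^*=1_{\{p\}}$. So $\Sh$ is a principal substitute for the groupoid of the Toeplitz algebra.
\end{example}

\section{Breaking orbits down to an AF groupoid}\label{sec:break}

For a minimal homeomorphism of the Cantor set, breaking a single orbit leaves an AF subgroupoid \cite{Putnam}. In general we must break more orbits, but a meagre set of them is always enough.

\begin{proposition}\label{prop:AF}
Let $\G$ be an effective Cantor groupoid with unit space $X$. Then $\G$ has a dense, wide, open AF subgroupoid $\A$. For any such $\A$, the set $E=s(\G\setminus\A)$ has the following properties.
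\begin{enumerate}
\item $E$ is $\G$-invariant, and every arrow of $\G\setminus\A$ lies in $\G|_E$.
\item $E$ is a countable union of closed nowhere dense subsets of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
List the non-empty compact open bisections of $\G$ as $B_1,B_2,\dots$. We construct elementary subgroupoids $X=\A_0\subset\A_1\subset\cdots$ with $\A_n\cap B_n\neq\emptyset$. Their union is the required subgroupoid.

Given $\A_{n-1}$, choose $g\in B_n$ such that $s(g)$ has trivial isotropy. If $s(g)$ and $r(g)$ are in the same $\A_{n-1}$-orbit, then $g\in\A_{n-1}$, and we put $\A_n=\A_{n-1}$. Otherwise, cut a tower system for $\A_{n-1}$ so that $s(g)$ and $r(g)$ lie in different towers, and renumber the levels so that both points lie in bases. Let $B\ni g$ be a compact open bisection whose source and range are contained in these two bases. Cut again so that $s(B)$ and $r(B)$ are themselves bases, and stack the two towers along $B$. Let $\A_n$ be the union of the new tower system.

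For (1), suppose that $r(k)=s(g)$, where $g\in\G\setminus\A$ and $k\in\G$. At least one of $k$ and $gk$ lies outside $\A$, and both have source $s(k)$. So $s(k)\in E$. Thus $E$ is invariant, and the second assertion follows.

For (2), each $B_n\setminus\A$ is compact and has empty interior, because $\A$ is open and dense. The source map is a homeomorphism from $B_n$ onto a clopen set. So $s(B_n\setminus\A)$ is closed and nowhere dense, and $E$ is the union of these sets.
\end{proof}

We call $E$ the \emph{broken set}. Outside $E$, the groupoids $\G$ and $\A$ coincide. Note that $E$ is usually dense, and that it may have full measure for every $\A$-invariant probability measure.

\section{AF groupoids in general position}\label{sec:position}

We now place $\A$ inside $\J$ in such a way that $\J$ creates no new arrows between points of $E$. This is possible because the towers in a clopen-transitive groupoid are subject to no constraint on their sizes.

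\begin{theorem}\label{thm:position}
Let $\A$ be an AF Cantor groupoid with unit space $X$, and let $E\subset X$ be a countable union of closed nowhere dense sets. Let $\J$ be a principal, clopen-transitive Cantor groupoid with unit space $Y$. Then there is a homeomorphism $h:X\to Y$ such that, when $Y$ is identified with $X$ by means of $h$,
\[ \A\subset\J\qquad\text{and}\qquad\J|_E=\A|_E . \]
\end{theorem}

\begin{proof}
Write $\A$, $E$ and $\J$ as increasing unions
\[ \A=\bigcup_{n\geq0}\A_n,\qquad E=\bigcup_{n\geq1}E_n,\qquad \J=\bigcup_{n\geq1}S_n , \]
where the $\A_n$ are elementary with $\A_0=X$, the $E_n$ are closed and nowhere dense, and the $S_n$ are compact. Fix metrics on $X$ and $Y$.

A \emph{matching} consists of a tower system $(e^t_{ij})$ in $\A$ and a tower system $(f^t_{ij})$ in $\J$ with the same index set. We call $e^t_{ij}$ and $f^t_{ij}$ \emph{partners}. A cut on either side of a matching can be copied on the other side, since a Cantor set can be split into any finite number of non-empty clopen sets. A stacking in $\A$ can be copied in $\J$, since $\J$ is clopen-transitive.

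Start with the matching in which each side has a single level. At stage $n\geq1$ we perform three steps.

\emph{Step 1.} Cut and stack so that the tower system in $\A$ has union $\A_n$, and copy these operations in $\J$.

\emph{Step 2.} Cut so that all levels, on both sides, have diameter less than $1/n$.

\emph{Step 3.} Let $(e^t_{ij})$, $(f^t_{ij})$ be the current matching, and let $L_n=\bigcup_{t,i,j}f^t_{ij}$. The orbits of $\J$ are countable, so we can choose points $y_t\in f^t_{11}$ which lie in pairwise distinct $\J$-orbits. Let $F$ be the finite set $\{f^t_{i1}\cdot y_t\}_{t,i}$. An arrow of $\J$ between two points of $F$ must join two points with the same index $t$. Since $\J$ is principal, such an arrow belongs to $L_n$. So the compact set $(r,s)(S_n\setminus L_n)$ is disjoint from $F\times F$. Therefore there are clopen sets $N_t$ with $y_t\in N_t\subsetneq f^t_{11}$ such that $N=\bigcup_{t,i}f^t_{i1}\cdot N_t$ satisfies
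\begin{equation}\label{eq:position}
S_n\cap\J|_N\subset L_n .
\end{equation}
On the other side, the set $\bigcup_i e^t_{1i}\cdot(E_n\cap e^t_{ii})$ is closed and nowhere dense in $e^t_{11}$. So it is contained in a non-empty clopen set $M_t\subsetneq e^t_{11}$. Cut every tower in two, making $M_t$ the partner of $N_t$ and $e^t_{11}\setminus M_t$ the partner of $f^t_{11}\setminus N_t$. After this cut, $E_n$ is covered by levels whose partners lie in $N$. This ends stage $n$.

The levels form refining sequences of partitions of $X$ and $Y$, with mesh tending to zero, and partners are nested in the same way. So there is a unique homeomorphism $h:X\to Y$ which maps every level onto its partner. Consider partners $e$ and $f$ from some stage. At each later stage, $e$ is a disjoint union of bisections, and $f$ is the union of their partners. Hence the partial homeomorphisms $h\circ e$ and $f\circ h$ agree on arbitrarily fine partitions of $s(e)$, and so they are equal. Identifying $Y$ with $X$, we obtain $\A_n=L_n\subset\J$ for all $n$.

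Finally, let $g\in\J|_E$. For $n$ large, $g\in S_n$ and both $s(g)$ and $r(g)$ lie in $E_n$. At stage $n$ we arranged that $E_n\subset N$. So \eqref{eq:position} gives $g\in L_n\subset\A$.
\end{proof}

\section{Restoring the broken orbits}\label{sec:restore}

Throughout this section, $\G$ is an effective Cantor groupoid with unit space $X$, and $\A$ and $E$ are as in Proposition~\ref{prop:AF}. Using Lemma~\ref{lem:J} and Theorem~\ref{thm:position}, we fix an amenable, principal, clopen-transitive groupoid $\J\subset\Germ(X)$ such that
\begin{equation}\label{eq:standing}
\A\subset\G\cap\J,\qquad \G\setminus\A\subset\G|_E,\qquad \J|_E\subset\A .
\end{equation}
Let $\HH$ be the subgroupoid of $\Germ(X)$ generated by $\G$ and $\J$. It is open in $\Germ(X)$, hence \'etale and effective. It is second countable, because it is covered by the finite products of compact open bisections of $\G$ and $\J$. Both $\G$ and $\J$ are wide open subgroupoids of $\HH$. In particular, $\HH$ is clopen-transitive. We have yet to show that it is Hausdorff.

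Let $X_1$ be the union of the $\J$-orbits that meet $E$, and let $X_0=X\setminus X_1$. Both sets are Borel.

\begin{lemma}\label{lem:normal}
Every arrow of $\HH$ either lies in $\J$ or has the form $agb$ with $a,b\in\J$ and $g\in\G|_E$. Consequently, $X_0$ and $X_1$ are $\HH$-invariant, and
\[ \HH|_{X_0}=\J|_{X_0},\qquad \HH|_E=\G|_E . \]
\end{lemma}

\begin{proof}
Since $\A\subset\J$, any arrow of $\HH$ can be written as $j_0g_1j_1\cdots g_mj_m$ with $m\geq0$, $j_i\in\J$ and $g_i\in\G\setminus\A$. Suppose that $m\geq1$. Each $g_i$ has source and range in $E$. So for $0<i<m$ we have $j_i\in\J|_E\subset\G$. Thus $g_1j_1\cdots g_m\in\G|_E$, which proves the first statement.

An arrow $agb$ as in the statement has source and range in $X_1$. This gives the invariance and the first equality. If its source and range are in $E$, then $a,b\in\J|_E\subset\G$. Together with $\J|_E\subset\G$, this gives the second equality.
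\end{proof}

For $x\in X_1$, choose an arrow $j_x\in\J$ with $r(j_x)=x$ and $s(j_x)\in E$, taking $j_x=x$ when $x\in E$. We make the choice Borel by using the first suitable member of a countable cover of $\J$ by open bisections. By Lemma~\ref{lem:normal}, there is a homomorphism
\[ \pi:\HH|_{X_1}\to\G|_E,\qquad \pi(k)=j_{r(k)}^{-1}\,k\,j_{s(k)} . \]
It is the identity on $\G|_E$, and it maps $\J|_{X_1}$ into $\A$.

\begin{proposition}\label{prop:amalgam}
The groupoid $\HH$ is Hausdorff. If $\G$ is principal, then so is $\HH$. If $\G$ is amenable, then so is $\HH$.
\end{proposition}

\begin{proof}
An \'etale groupoid with Hausdorff unit space is Hausdorff if its unit space is closed. Let $k\in\HH$ be a limit of units, and note that $s(k)=r(k)=:x$. If $x\in X_0$, then $k\in\J$, so $k$ is a unit. Suppose that $x\in X_1$. Conjugating by an open bisection through $j_x$, we see that $\pi(k)=j_x^{-1}kj_x$ is also a limit of units. But $\pi(k)$ lies in $\G$, which is open in $\HH$ and Hausdorff. So $\pi(k)$ is a unit, and hence so is $k$.

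The isotropy of $\HH$ is trivial on $X_0$, and $\pi$ is injective on the isotropy group of each point of $X_1$. This proves the second statement.

Suppose that $\G$ is amenable. Let $\mu_n^x$ and $\nu_n^x$ be measures as in Theorem~\ref{thm:borel} for $\G$ and $\J$, respectively. Define probability measures on the range fibres of $\HH$ by
\[ m_n^x=\nu_n^x\quad(x\in X_0),\qquad m_n^x=j_x\,\mu_n^{s(j_x)}\quad(x\in X_1). \]
They depend in a Borel way on $x$. They are asymptotically invariant under $\HH|_{X_0}=\J|_{X_0}$. For $k\in\HH|_{X_1}$, put $g=\pi(k)$. Then $kj_{s(k)}=j_{r(k)}g$, and so
\[ \|k\,m_n^{s(k)}-m_n^{r(k)}\|_1=\|g\,\mu_n^{s(g)}-\mu_n^{r(g)}\|_1\longrightarrow0 . \]
By Theorem~\ref{thm:borel}, $\HH$ is amenable.
\end{proof}

\begin{proposition}\label{prop:twist}
Every twist $\Sigma$ over $\G$ is the restriction of a twist $\Omega$ over $\HH$. If $\Sigma$ is trivial, then $\Omega$ can be taken to be trivial.
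\end{proposition}

\begin{proof}
The last statement is clear. In general, $\Sigma$ has a continuous multiplicative section $\kappa$ over $\A$. Indeed, $\A$ is built from $X$ by cutting and stacking. At each stacking we lift the connecting bisections continuously, which is possible because they are compact and totally disconnected, and we extend multiplicatively. We use $\kappa$ to identify $\Sigma|_\A$ with $\A\times\T$.

We first define $\Omega$ as a central extension of $\HH$ by $\T$, without a topology. Over $X_0$ it is $\J|_{X_0}\times\T$, and over $X_1$ it is the pullback of $\Sigma$ by $\pi$. The map $\kappa\circ\pi$ trivializes this pullback over $\J|_{X_1}$, so $\Omega|_\J=\J\times\T$. Since $\pi$ is the identity on $\G|_E$, we have $\Omega=\Sigma$ over $\G|_E$. The two identifications agree over $\A|_E$. The rest of $\G$ is the reduction to the invariant set $X\setminus E$, which is contained in $\A$, and there both $\Omega$ and $\Sigma$ have been identified with the trivial extension. Thus $\Sigma$ and $\J\times\T$ are subgroupoids of $\Omega$, and they meet in $\A\times\T$.

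By a \emph{$\G$-section} we mean a continuous section of $\Sigma$ over an open bisection of $\G$. By a \emph{$\J$-section} we mean a continuous section of $\J\times\T$ over an open bisection of $\J$. Near an arrow of the open set $\A$, the two notions coincide. Call a finite product of such sections \emph{basic}. Basic sections are closed under products and inverses, and their domains cover $\HH$.

We claim that a basic section $w$ whose domain contains a unit $x$ is given near $x$ by a continuous $\T$-valued function on $X$. Apply the reduction in the proof of Lemma~\ref{lem:normal} to the factors of $w$ at $x$, shrinking their domains at each step. This shows that near $x$, either $w$ is a $\J$-section or $w=a\gamma b$, where $a,b$ are $\J$-sections and $\gamma$ is a $\G$-section passing over an arrow of $\G|_E$. In the first case the claim is clear. In the second case, $ba$ passes over an arrow of $\J|_E\subset\A$, so it is locally a $\G$-section. Then $a^{-1}wa=\gamma ba$ is a $\G$-section through a unit, hence locally a continuous $\T$-valued function. Since $\T$ is central, the same holds for $w$.

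By the claim, any two basic sections differ by a continuous $\T$-valued function on their common domain. So they are the local trivializations of a principal $\T$-bundle structure on $\Omega$. Multiplication and inversion are continuous because they preserve basic sections. The topology restricts to the given one on $\Sigma$.
\end{proof}

We summarize what has been proved so far.

\begin{theorem}\label{thm:transitive}
Let $(\G,\Sigma)$ be a twisted Cantor groupoid which is amenable and effective. Then it has an extension $(\HH,\Omega)$ which is amenable, effective and clopen-transitive. If $\G$ is principal, or if $\Sigma$ is trivial, then the extension can be chosen with the same property.
\end{theorem}

\section{Constructing $\Otwo$}\label{sec:O2}

By Lemma~\ref{lem:pi}, the groupoid in Theorem~\ref{thm:transitive} is a model for a UCT Kirchberg algebra. It remains to remove the $K$-theory. The Toeplitz construction does this at the price of enlarging the unit space and destroying minimality. Theorem~\ref{thm:transitive} lets us undo both effects.

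\begin{proposition}\label{prop:kill}
In Theorem~\ref{thm:transitive}, the extension can be chosen so that, in addition, the maps
\[ K_*(C^*_r(\G,\Sigma))\to K_*(C^*_r(\HH,\Omega))\qquad\text{and}\qquad H_*(\G)\to H_*(\HH) \]
on $K$-theory and on groupoid homology are zero.
\end{proposition}

\begin{proof}
Let $X=\G^{(0)}$ and $A=C^*_r(\G,\Sigma)$, and let $\Sh$, $W$, $p$ and $v$ be as in Example~\ref{ex:S}. The product $\G\times\Sh$ is amenable and effective, and it is principal if $\G$ is. Its unit space $X\times W$ is a Cantor set. With the twist $\Sigma\times\Sh$, its $\mathrm C^*$-algebra is $A\otimes C^*(\Sh)$. The reduction of $\G\times\Sh$ to the clopen set $X\times\{p\}$ is $\G$, and the corresponding inclusion is
\[ \iota:A\to A\otimes C^*(\Sh),\qquad \iota(a)=a\otimes(1-vv^*). \]
The homomorphism $a\mapsto a\otimes1$ is the orthogonal sum of $\iota$ and its own conjugate by the isometry $1\otimes v$. Hence $K_*(\iota)=0$.

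Apply Theorem~\ref{thm:transitive} to $(\G\times\Sh,\Sigma\times\Sh)$ to obtain $(\HH',\Omega')$. Let $(\HH,\Omega)$ be the reduction of $(\HH',\Omega')$ to $X\times\{p\}$. It is amenable, effective and clopen-transitive, and it extends $(\G,\Sigma)$. It is principal if $\G$ is, and untwisted if $\Sigma$ is trivial.

The algebra $C^*_r(\HH,\Omega)$ is a corner of the simple algebra $C^*_r(\HH',\Omega')$, so this inclusion induces an isomorphism on $K$-theory. The composition
\[ A\to C^*_r(\HH,\Omega)\to C^*_r(\HH',\Omega') \]
factors through $\iota$. So the first map is zero on $K$-theory.

The argument for homology is the same. The map $H_*(\G)\to H_*(\G\times\Sh)$ is the cross product with the class $[1_{\{p\}}]=[1_W]-[1_{\psi(W)}]=0$ in $H_0(\Sh)$; see \cite{MatuiProducts}. The map $H_*(\HH)\to H_*(\HH')$ is an isomorphism, because $X\times\{p\}$ is a clopen set meeting every orbit \cite{MatuiHomology}.
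\end{proof}

\begin{theorem}\label{thm:main}
Let $(\G,\Sigma)$ be a twisted Cantor groupoid. The following are equivalent.
\begin{enumerate}
\item $\G$ is amenable and effective.
\item $\G$ is a wide open subgroupoid of a model $(\HH,\Omega)$ for $\Otwo$, with $\Omega|_\G=\Sigma$.
\end{enumerate}
When these conditions hold, $\HH$ can be chosen to be clopen-transitive with $H_*(\HH)=0$. Moreover, $\HH$ can be chosen principal if $\G$ is principal, and $\Omega$ can be chosen trivial if $\Sigma$ is trivial.
\end{theorem}

\begin{proof}
A model for $\Otwo$ is effective by definition, and it is amenable because $\Otwo$ is nuclear. Both properties pass to open subgroupoids. So (2) implies (1).

Assume (1). Repeated use of Proposition~\ref{prop:kill} gives a chain of extensions
\[ (\G,\Sigma)=(\G_0,\Sigma_0)\subset(\G_1,\Sigma_1)\subset(\G_2,\Sigma_2)\subset\cdots \]
in which each inclusion is zero on $K$-theory and on homology. All the $\G_n$ are amenable open subgroupoids of $\Germ(\G^{(0)})$, and $\G_1$ is clopen-transitive. Let $\HH=\bigcup_n\G_n$ and $\Omega=\bigcup_n\Sigma_n$. Any two arrows of $\HH$ lie in one of the Hausdorff open sets $\G_n$, so $\HH$ is Hausdorff. It is also second countable, effective, amenable and clopen-transitive. It is principal if $\G$ is, and $\Omega$ is trivial if $\Sigma$ is.

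Every compact subset of $\HH$ lies in some $\G_n$. Therefore $B=C^*_r(\HH,\Omega)$ is the inductive limit of the algebras $C^*_r(\G_n,\Sigma_n)$, and $H_*(\HH)$ is the inductive limit of the groups $H_*(\G_n)$. Hence $K_*(B)=0$ and $H_*(\HH)=0$. The algebra $B$ is separable, unital and nuclear, and it satisfies the UCT. It is simple and purely infinite by Lemma~\ref{lem:pi}. By the Kirchberg--Phillips theorem \cite{Phillips}, $B\cong\Otwo$.
\end{proof}

\begin{corollary}\label{cor:cartan}
Let $A$ be a separable unital $\mathrm C^*$-algebra, and let $D\subset A$ be a Cartan subalgebra with Cantor spectrum. Then $A$ is nuclear if and only if there is a unital embedding $\Phi:A\to\Otwo$ such that $\Phi(D)$ is a Cartan subalgebra of $\Otwo$. If $A$ is nuclear and $D$ is a $\mathrm C^*$-diagonal in $A$, then $\Phi(D)$ can be made a $\mathrm C^*$-diagonal in $\Otwo$.
\end{corollary}

\begin{proof}
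Write $A=C^*_r(\G,\Sigma)$ and $D=C(\G^{(0)})$, with $\G$ effective. If $A$ is nuclear, then $\G$ is amenable and Theorem~\ref{thm:main} applies. Conversely, suppose that $\Phi$ exists. It sends normalizers of $D$ to normalizers of $\Phi(D)$. So $\G$ is an open subgroupoid of the groupoid associated to $(\Otwo,\Phi(D))$, which is amenable. Hence $\G$ is amenable and $A$ is nuclear.
\end{proof}

\begin{corollary}
Let $(\G,\Sigma)$ be amenable and effective. Suppose that its unit space $X$ is non-compact, totally disconnected and has no isolated points. Then $(\G,\Sigma)$ has an extension which is a model for $\Otwo\otimes\mathcal K$.
\end{corollary}

\begin{proof}
Adjoin one unit $\infty$, with trivial isotropy, to obtain a twisted groupoid over the one-point compactification of $X$. It is an effective Cantor groupoid, and it is amenable by Theorem~\ref{thm:borel}. Extend it to a model $(\HH,\Omega)$ for $\Otwo$. Then $(\HH|_X,\Omega|_X)$ extends $(\G,\Sigma)$. Its $\mathrm C^*$-algebra is a non-unital hereditary subalgebra of $\Otwo$. By Zhang's dichotomy and Brown's stable isomorphism theorem, it is isomorphic to $\Otwo\otimes\mathcal K$.
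\end{proof}

\section{Arbitrary unit spaces and isotropy}\label{sec:general}

A general groupoid need not be open in any minimal one with the same unit space, since minimality imposes a certain homogeneity on that space. We therefore pass to a cover first. The construction is a separable version of the translation action of a groupoid on its Stone--\v Cech compactification.

\begin{lemma}\label{lem:cover}
Let $\G$ be a groupoid with compact unit space $X$. Then $\G$ acts freely on a Cantor set $Y$, with surjective anchor map $\rho:Y\to X$.
\end{lemma}

\begin{proof}
Let $\mathfrak B$ be a countable base for $\G$ which consists of open bisections and is closed under products and inverses. Each $B\in\mathfrak B$ gives a bijection $g\mapsto Bg$ from $r^{-1}(s(B))$ onto $r^{-1}(r(B))$. If $B\cap X=\emptyset$, then this map has no fixed points. In that case, choose a partition of the set $\G$ into three sets $C_1,C_2,C_3$ with $BC_i\cap C_i=\emptyset$ for each $i$.

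Let $\mathfrak A$ be a countable Boolean algebra of subsets of $\G$ which contains all the sets chosen in this way and is closed under $C\mapsto BC$ for all $B\in\mathfrak B$. It contains $r^{-1}(U)=U\G$ for every $U\in\mathfrak B$ with $U\subset X$. Let $Y_0$ be the space of ultrafilters on $\mathfrak A$. It is compact, metrizable and totally disconnected.

For $y\in Y_0$, the intersection $\bigcap_{C\in y}\overline{r(C)}$ is a single point $\rho(y)$. For $U\in\mathfrak B$ with $U\subset X$ we have
\[ \rho(y)\in U\implies r^{-1}(U)\in y\implies\rho(y)\in\overline U . \]
So $\rho$ is continuous. Principal ultrafilters show that it is surjective.

Let $g\in\G$ and $\rho(y)=s(g)$, and choose $B\in\mathfrak B$ containing $g$. Then $r^{-1}(s(B))\in y$, so the sets $BC$ with $C\in y$ generate an ultrafilter $g\cdot y$. It does not change if $B$ is replaced by a smaller neighbourhood of $g$. Hence it is independent of $B$, and $\rho(g\cdot y)=r(g)$. This defines an action of $\G$. The action is continuous, because over $B$ it is given by a fixed homeomorphism between clopen subsets of $Y_0$.

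If $g$ is not a unit, we may take $B$ disjoint from $X$. Then $y$ contains one of the associated sets $C_i$, while $g\cdot y$ contains the disjoint set $BC_i$. So the action is free. Finally, let $Y$ be the product of $Y_0$ and a Cantor set on which $\G$ acts trivially.
\end{proof}

\begin{theorem}\label{thm:general}
Let $(\G,\Sigma)$ be an amenable twisted groupoid with compact unit space. Then there are a principal Cantor model $(\HH,\Omega)$ for $\Otwo$ and a unital embedding
\[ \Phi:C^*_r(\G,\Sigma)\to C^*_r(\HH,\Omega)\cong\Otwo \]
with the following properties.
\begin{enumerate}
\item $\Phi$ maps $C(\G^{(0)})$ into the $\mathrm C^*$-diagonal $C(\HH^{(0)})$.
\item $\Phi$ maps every element supported in an open bisection to a normalizer of $C(\HH^{(0)})$.
\item $\Phi$ intertwines the canonical conditional expectations.
\end{enumerate}
If $\Sigma$ is trivial, then $\Omega$ can be chosen trivial.
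\end{theorem}

\begin{proof}
Let $Y$ be as in Lemma~\ref{lem:cover}. The transformation groupoid $\G\ltimes Y$ is an amenable, principal Cantor groupoid. The projection $q:\G\ltimes Y\to\G$ is a proper surjective homomorphism, and it maps the source fibre at $y$ bijectively onto the source fibre at $\rho(y)$. So pulling back compactly supported sections gives a unital $^*$-homomorphism which identifies the regular representations at $y$ and at $\rho(y)$. Since $\rho$ is surjective, it extends to an embedding
\[ C^*_r(\G,\Sigma)\to C^*_r(\G\ltimes Y,q^*\Sigma). \]
The preimage under $q$ of an open bisection is an open bisection, and the preimage of the unit space is the unit space. So this embedding has properties (1)--(3). Compose it with the inclusion given by Theorem~\ref{thm:main} for $(\G\ltimes Y,q^*\Sigma)$.
\end{proof}

In particular, for every Cartan subalgebra $D$ of a separable unital nuclear $\mathrm C^*$-algebra $A$, there is a unital embedding of $A$ into $\Otwo$ which maps $D$ into a $\mathrm C^*$-diagonal and maps normalizers to normalizers.

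\section{Consequences and examples}\label{sec:examples}

We first determine how many groupoids can share a model.

\begin{corollary}\label{cor:countable}
Let $\G_1,\G_2,\dots$ be amenable, effective Cantor groupoids. There is an untwisted Cantor model $\HH$ for $\Otwo$ such that every $\G_i$ is isomorphic to a wide open subgroupoid of $\HH$. If all the $\G_i$ are principal, then $\HH$ can be chosen principal.
\end{corollary}

\begin{proof}
Take the disjoint union of the $\G_i$ and adjoin one unit at infinity. This is an amenable, effective Cantor groupoid. Let $\HH$ be a clopen-transitive extension as in Theorem~\ref{thm:main}. The unit space of $\G_i$ is a non-empty clopen subset of $\HH^{(0)}$. Conjugating by a bisection from this set onto $\HH^{(0)}$ makes $\G_i$ wide.
\end{proof}

\begin{proposition}\label{prop:nouniversal}
No Cantor groupoid contains the transformation groupoids of all odometers as open subgroupoids.
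\end{proposition}

\begin{proof}
A Cantor groupoid has only countably many compact open subsets. So it has only countably many open subgroupoids that are generated by a compact open set. The transformation groupoid of an odometer is generated by one compact open bisection. These groupoids fall into continuum many isomorphism classes, since the group $H_0$ together with the class of the unit determines the supernatural number of the odometer.
\end{proof}

So the dependence of $\HH$ on $\G$ in Theorem~\ref{thm:main} cannot be removed. Next we turn to groups.

\begin{corollary}
A countable group $\Gamma$ is exact if and only if there are a $\mathrm C^*$-diagonal $D\subset\Otwo$ with Cantor spectrum and a unitary representation of $\Gamma$ in $\Otwo$ which normalizes $D$ and acts freely on its spectrum.
\end{corollary}

\begin{proof}
A countable group is exact if and only if it acts amenably on a compact metrizable space \cite{Ozawa}. Given such an action, apply Lemma~\ref{lem:cover} to its transformation groupoid. This gives a free amenable action of $\Gamma$ on the Cantor set, to which Theorem~\ref{thm:main} applies. Conversely, given $D$ and the representation, the transformation groupoid of the action is an open subgroupoid of the groupoid associated to $(\Otwo,D)$. So the action is amenable.
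\end{proof}

\begin{corollary}
The topological full group of any amenable, effective Cantor groupoid is a subgroup of the topological full group $[[\HH]]$ of an untwisted model $\HH$ for $\Otwo$, where $[[\HH]]$ is simple and integrally acyclic.
\end{corollary}

\begin{proof}
Take $\HH$ as in Theorem~\ref{thm:main}. Being clopen-transitive, it is minimal and purely infinite, and it has comparison. For a minimal Cantor groupoid with comparison, the vanishing of all homology groups implies that the topological full group is integrally acyclic \cite{LiFull}. In particular $[[\HH]]$ is perfect. For a minimal, effective, purely infinite Cantor groupoid, the commutator subgroup of the topological full group is simple \cite{MatuiSFT}.
\end{proof}

\begin{example}
Let a countable amenable group $\Gamma$ act freely on the Cantor set $X$. Then
\[ C(X)\subset C(X)\rtimes\Gamma\subset\Otwo , \]
where $C(X)$ is a $\mathrm C^*$-diagonal in $\Otwo$ and the associated groupoid is untwisted. Thus every such action, whatever its entropy or its invariant measures, is obtained by breaking orbits in a principal model for $\Otwo$.
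\end{example}

\begin{example}
Let $\varphi$ be a local homeomorphism of the Cantor set whose eventually periodic points have empty interior. Its Deaconu--Renault groupoid is amenable and effective, so it is a wide open subgroupoid of a model for $\Otwo$. The same holds for any finite product of such groupoids. In particular it holds for the square of the Cuntz groupoid, in contrast with the non-embedding results of \cite{BS2, GG} for the standard target.
\end{example}

\begin{example}
The orbit-breaking groupoids of \cite{DPS} have unit spaces containing tori, so Theorem~\ref{thm:main} does not apply to them directly. Theorem~\ref{thm:general} applies to those with compact unit space, and equally to the Deaconu--Renault groupoid of every local homeomorphism of a compact metric space.
\end{example}

\begin{remark}
We record what has not been proved. Our embeddings have target $\Otwo$, so they do not address the realization of non-zero maps on $K$-theory, which is carried out in \cite{DPS} for particular models. Also, $\G$ is open in $\HH$ but need not be closed, and we do not obtain a conditional expectation from $\Otwo$ onto $C^*_r(\G,\Sigma)$. Finally, the Toeplitz step destroys invariant measures. So the method does not decide whether a groupoid with a faithful invariant measure is open in a model for an AF algebra.
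\end{remark}

\begin{thebibliography}{99}

\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{BarlakLi} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. 316 (2017), 748--769.

\bibitem{BS1} N. Brownlowe and A. P. W. S{\o}rensen, \emph{Leavitt $R$-algebras over countable graphs embed into $L_{2,R}$}, J. Algebra 454 (2016), 334--356.

\bibitem{BS2} N. Brownlowe and A. P. W. S{\o}rensen, \emph{$L_{2,\Z}\otimes L_{2,\Z}$ does not embed in $L_{2,\Z}$}, J. Algebra 456 (2016), 1--22.

\bibitem{DPS} R. J. Deeley, I. F. Putnam and K. R. Strung, \emph{Orbit-breaking in Deaconu--Renault groupoids and models for UCT Kirchberg algebras}, arXiv:2609.31883.

\bibitem{ES1} S. Evington and P. Sibbel, \emph{Principal groupoid models for stable UCT Kirchberg algebras}, arXiv:2605.30147.

\bibitem{ES2} S. Evington and P. Sibbel, \emph{Every classifiable simple $\mathrm C^*$-algebra has a $\mathrm C^*$-diagonal}, arXiv:2611.04648.

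\bibitem{GG} E. Gardella and J. Gundelach, \emph{Embeddings of $L^p$-operator algebras}, arXiv:2601.15204.

\bibitem{GPS} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Affable equivalence relations and orbit structure of Cantor dynamical systems}, Ergodic Theory Dynam. Systems 24 (2004), 441--475.

\bibitem{KP} E. Kirchberg and N. C. Phillips, \emph{Embedding of exact $\mathrm C^*$-algebras in the Cuntz algebra $\Otwo$}, J. Reine Angew. Math. 525 (2000), 17--53.

\bibitem{Krieger} W. Krieger, \emph{On a dimension for a class of homeomorphism groups}, Math. Ann. 252 (1980), 87--95.

\bibitem{Kumjian} A. Kumjian, \emph{On $\mathrm C^*$-diagonals}, Canad. J. Math. 38 (1986), 969--1008.

\bibitem{LiCartan} X. Li, \emph{Every classifiable simple $\mathrm C^*$-algebra has a Cartan subalgebra}, Invent. Math. 219 (2020), 653--699.

\bibitem{LiFull} X. Li, \emph{Ample groupoids, topological full groups, algebraic $K$-theory spectra and infinite loop spaces}, Forum Math. Pi 13 (2025).

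\bibitem{MatuiHomology} H. Matui, \emph{Homology and topological full groups of \'etale groupoids on totally disconnected spaces}, Proc. Lond. Math. Soc. 104 (2012), 27--56.

\bibitem{MatuiSFT} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. 705 (2015), 35--84.

\bibitem{MatuiProducts} H. Matui, \emph{\'Etale groupoids arising from products of shifts of finite type}, Adv. Math. 303 (2016), 502--548.

\bibitem{MR} J. Melleray and S. Robert, \emph{From invariant measures to orbit equivalence, via locally finite groups}, arXiv:2109.04701.

\bibitem{NO} P. Nyland and E. Ortega, \emph{Topological full groups of ample groupoids with applications to graph algebras}, Internat. J. Math. 30 (2019), 1950018.

\bibitem{Ozawa} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 691--695.

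\bibitem{Phillips} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $\mathrm C^*$-algebras}, Doc. Math. 5 (2000), 49--114.

\bibitem{Putnam} I. F. Putnam, \emph{The $\mathrm C^*$-algebras associated with minimal homeomorphisms of the Cantor set}, Pacific J. Math. 136 (1989), 329--353.

\bibitem{RenaultCartan} J. Renault, \emph{Cartan subalgebras in $\mathrm C^*$-algebras}, Irish Math. Soc. Bull. 61 (2008), 29--63.

\bibitem{RenaultBorel} J. Renault, \emph{Topological amenability is a Borel property}, Math. Scand. 117 (2015), 5--30.

\bibitem{SW} P. Sibbel and W. Winter, \emph{A Cantor spectrum diagonal in $\Otwo$}, Proc. Amer. Math. Soc. Ser. B 12 (2025).

\bibitem{Sims} A. Sims, \emph{Hausdorff \'etale groupoids and their $\mathrm C^*$-algebras}, in: Operator algebras and dynamics: groupoids, crossed products, and Rokhlin dimension, Birkh\"auser, 2020.

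\bibitem{SWW} D. Sullivan, B. Weiss and J. D. M. Wright, \emph{Generic dynamics and monotone complete $\mathrm C^*$-algebras}, Trans. Amer. Math. Soc. 295 (1986), 795--809.

\bibitem{Takeishi} T. Takeishi, \emph{On nuclearity of $\mathrm C^*$-algebras of Fell bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci. 50 (2014), 251--268.

\end{thebibliography}

\end{document}
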